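# Schur's lemma fails for Einstein Finsler metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Finsler metric is Einstein if $\mathrm{Ric}=\lambda(x)F^2$. Bao and Robles asked whether $\lambda$ must be constant in dimension $n\ge3$, as it is for Riemannian metrics. We show that the answer is no in every such dimension. The counterexamples are complete, reversible and real-analytic, with flag curvature arbitrarily close to $-1$, and $\lambda$ can be prescribed in an infinite-dimensional family. Schur's lemma also fails for Lorentz–Finsler metrics that are analytic and nondegenerate up to the light cone.

## 1. Introduction

Finsler metrics here are smooth and strongly convex on the whole slit tangent bundle, and $L=F^2$. Lorentz–Finsler metrics $L$ are *proper* in the sense of Javaloyes, Sánchez and Villaseñor [JSV]: $L$ is positive on a connected cone in each tangent space, and it extends smoothly, with Lorentzian fundamental tensor, to the boundary of that cone, where it vanishes. The Ricci scalar $\mathrm{Ric}$ is the trace of the Jacobi operator. The metric is *Einstein* if $\mathrm{Ric}=\lambda L$ for a function $\lambda$ of position alone.

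For a pseudo-Riemannian metric in dimension $n\geq 3$, the contracted Bianchi identity forces $\lambda$ to be constant. This is Schur's lemma, and it is the reason the cosmological constant is constant. Whether it holds for Finsler metrics is a well-known question of Bao and Robles [BR]. The main known cases are:

- Randers metrics (Robles [R]);
- Berwald metrics (Deng, Kertész and Yan [DKY]);
- positive definite metrics with vanishing mean Landsberg tensor, and pseudo-Finsler metrics with quadratic Ricci scalar (Villaseñor [V]).

The first result in [V] comes from the diffeomorphism invariance of the Finslerian Einstein–Hilbert functional, whose Palatini version is the subject of [JSV]. The general question is recorded as open in June 2026 in [HVF], which also stresses its interest in Lorentzian signature. We answer it in both signatures.

Put $\Sigma=\{r\in\mathbb C:\operatorname{Re}r^2>-1\}$ and $\|\ell\|=\sup_\Sigma e^{|\operatorname{Re}r|}|\ell(r)|$.

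**Theorem A.** *For each $n\ge3$ there are $\varepsilon_0,C>0$ with the following property. Let $\ell$ be even and holomorphic on $\Sigma$, continuous on $\overline\Sigma$ and real on $\mathbb R$. Assume that $e^{|\operatorname{Re}r|}\ell(r)\to0$ at infinity and $\|\ell\|<\varepsilon_0$. Then $\mathbb R^n$ carries a complete, reversible, real-analytic, $O(n)$-invariant Finsler metric with*
$$\mathrm{Ric}=\big(-(n-1)+\ell(|x|)\big)F^2 .$$
*All its flag curvatures lie within $C\|\ell\|$ of $-1$.*

For example, one can take $\ell=\varepsilon/\cosh^2r$ with $\varepsilon$ small.

**Theorem B.** *Let $n\ge3$, and let $\lambda$ be any even real-analytic function near $0\in\mathbb R$. Then some ball about $0\in\mathbb R^n$ carries a reversible real-analytic Finsler metric with $\mathrm{Ric}=\lambda(|x|)F^2$.*

**Theorem C.** *For each $n\ge3$ there is a proper real-analytic Lorentz–Finsler metric on $(-\delta,\delta)\times\mathbb R^{n-1}$, for some $\delta>0$, with $\mathrm{Ric}=\lambda(r)L$ and $\lambda'(0)\neq0$. Here $r$ is the time coordinate.*

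Thus the Landsberg hypothesis in [V] cannot be dropped. In Theorem C, the Einstein-type scalar $(n+2)\mathrm{Ric}-Lg^{ab}\mathrm{Ric}_{\cdot a\cdot b}$ of [JSV], computed with the metric's own connection, equals $(2-n)\lambda(r)L$. So this scalar admits a variable cosmological term. We do not settle the question for closed manifolds.

**The lowest-order mechanism.** The following computation is not used in the proofs, but it is easy to check by hand. Let $\beta=|x|^2|y|^2-\langle x,y\rangle^2$. Linearized at the Euclidean metric, the Ricci scalar sends
$$\delta L=-|x|^2\beta\ \longmapsto\ 10(n-1)|x|^2|y|^2-5(n-2)\beta,\qquad \delta L=-\beta^2/|y|^2\ \longmapsto\ 6(n+1)\beta .$$
The term $-5(n-2)\beta$ is the one forced by the Bianchi identity, and the non-quadratic perturbation cancels it. Hence
$$F^2=|y|^2-|x|^2\beta-\frac{5(n-2)}{6(n+1)}\frac{\beta^2}{|y|^2}\quad\text{has}\quad \mathrm{Ric}=\big(10(n-1)|x|^2+O(|x|^6)\big)F^2 .$$

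**Method.** The Einstein equation for spherically symmetric metrics is a known PDE [MZ, SSU]. The difficulty is to solve it with regularity in every direction. We treat it as an evolution equation whose time variable is the *angular momentum* and whose state is a pair of holomorphic functions of the radius (§§2–3). We start the evolution at the radial directions by a Briot–Bouquet argument (§4), and continue it for all time by a stability argument (§5). Theorem C is proved in §6.

The link between curvature and Schwarzian derivatives used below is classical; see [AD]. The stability argument follows the usual pattern for a manifold of equilibria; compare [PSZ].

## 2. Curvature of rotationally symmetric metrics

Let $V$ be a Riemannian $(n-1)$-manifold of constant curvature $\kappa$, and let $I$ be an interval with coordinate $r$. Write covectors on $I\times V$ as $(\xi,\theta)$, and put $\mu=|\theta|$ and $b=\mu^2$. We consider Finsler metrics whose unit covectors are given by
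$$\xi^2=P(r,b).$$
Set $B=-P_b$, $J=P+bB$ and $\zeta=2J_b/J$. Then
$$2J_b=2bB_b=J\zeta. \tag{1}$$
Conversely, if (1) holds, then $P=J-bB$ satisfies $P_b=-B$. Define
$$u=\frac JB,\quad A=\frac{u-b}{uJ},\quad X=\sqrt A\,\partial_r,\quad \chi=\big(1+(u-b)\zeta\big)^{-1/2},\quad \phi_1=\chi\sqrt{u-b},\quad\phi_2=\sqrt u .$$

**Lemma 1.** *Along a unit-speed geodesic $\gamma$ with $\xi,\mu>0$, the Jacobi operator on $\dot\gamma^\perp$ has eigenvalues*
$$K_1=-\frac{X^2\phi_1}{\phi_1},\qquad K_2=-\frac{X^2\phi_2}{\phi_2}+\frac{\kappa b}{u^2}, \tag{2}$$
*with multiplicities $1$ and $n-2$. In particular $\mathrm{Ric}/F^2=K_1+(n-2)K_2$.*

*Proof.* Let $H(r,\xi,\mu)$ be the dual norm, $\Xi=\sqrt P$ and $T=\Xi-\mu\Xi_\mu$. Differentiation gives
$$T=J/\Xi,\qquad \Xi_\mu=-\mu T/\phi_2^2,\qquad \Xi_{\mu\mu}=-T/\phi_1^2. \tag{3}$$
From $H(r,\Xi,\mu)=1$ and Euler's identity we get $H_\xi=1/T$ and $H_\mu=\mu/u$. Since $\mu$ is conserved, the arclength derivative is $d/dt=X$. The geodesic projects to a geodesic $c(\vartheta)$ of $V$, traversed with speed $\dot\vartheta=\mu/u$.

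The covariant derivative along $\gamma$ preserves $g=g_{\dot\gamma}$, whose inverse is the Hessian of $H^2/2$. The group $O(n-2)$ of local isometries of $V$ fixing $c$ commutes with this derivative and with the Jacobi operator. So $\dot\gamma^\perp$ is the parallel sum of a fixed line $E_1$ and the space $E_2=c'^\perp\subset TV$, and the Jacobi operator is scalar on each.

The covector $\Xi_\mu\,dr+d\vartheta$ annihilates $\dot\gamma$ and $E_2$, and has squared length $-\Xi_{\mu\mu}/T=\phi_1^{-2}$. It takes the value $1$ on the Jacobi field $\partial_\vartheta$. The $E_1$-component of that field therefore has length $\phi_1$, which gives $K_1$.

Let $e$ be a parallel unit normal field along $c$. Its $g$-length is $(\mu/H_\mu)^{1/2}=\phi_2$, and by symmetry $e/\phi_2$ is parallel along $\gamma$. Killing fields of $V$ give the Jacobi fields $f(\vartheta)e$ with $f''=-\kappa f$. Hence $(X^2+K_2)(\phi_2f)=0$. Since $\phi_2^2\dot\vartheta=\mu$ is constant, this gives $K_2$. ∎

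The singularities of (2) at the turning points $u=b$ are removable. To see this, put $\Gamma=u_r^2/(4uJ)$ and $\partial=u_r^{-1}\partial_r$. Then $(Xu)^2=4(u-b)\Gamma$, and (2) becomes
$$-K_1=\partial\Gamma+\frac{\mathcal M\chi}{\chi},\qquad -K_2=\partial\Gamma-b\,\partial\Big(\frac{\Gamma-\kappa}{u}\Big), \tag{4}$$
where
$$\mathcal M=4(u-b)\Gamma\,\partial^2+\big(6\Gamma+2(u-b)\partial\Gamma\big)\partial .$$

Hyperbolic space has $\kappa=1$, $J=1$, $u=\sinh^2r$ and $\zeta=0$. For it,
$$\mathcal M=(1-s)\partial_r^2+(2+s)\coth r\,\partial_r,\qquad s:=\frac b{\sinh^2r}. \tag{5}$$

To prove Theorem A, we must solve (1) together with
$$K_1+(n-2)K_2=-(n-1)+\ell. \tag{6}$$

## 3. Solving the Einstein equation for $\zeta$

We work on $\Sigma$ and on a wedge
$$\Omega=\{z\in\mathbb C:|\operatorname{Im}z|<\operatorname{Re}z+d\},\qquad 0<d<\tfrac12 .$$
On either domain, let $\mathcal Y$ be the space of holomorphic functions $f$, continuous up to the boundary, with $e^{|\operatorname{Re}z|}f(z)\to0$ at infinity. It carries the weighted supremum norm. Let
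$$\mathcal X=\{f:\ f',f''\in\mathcal Y\},\qquad \|f\|_{\mathcal X}=\sup|f|+\|f'\|_{\mathcal Y}+\|f''\|_{\mathcal Y}.$$
This is a Banach algebra, up to an equivalent norm. On $\Sigma$ we keep only the even elements of $\mathcal X$ and $\mathcal Y$.

Take $\kappa=1$. We describe perturbations of hyperbolic space by $q,j,\omega\in\mathcal X$ in two ways.

**(I) Small angular momentum.** For $r\in\Sigma$ and a complex parameter $b$ near $0$, put
$$B=\frac1{\sinh^2r}+\frac q{\cosh^2r},\qquad J=1+\frac j{\cosh^2r},\qquad \zeta=\frac\omega{\cosh^2r}.$$

**(II) Larger angular momentum.** Let $m_0=2d$. For $b=\sinh^2m$ with $m\ge m_0$, and $r=m+z$ with $z\in\Omega$, put
$$B=\frac{1+q}{\sinh^2r},\qquad J=1+sj,\qquad \zeta=\frac\omega{\sinh^2r}.$$
Here the parameter is $\epsilon=e^{-2m}$. We have
$$s=\frac{(1-\epsilon)^2e^{-2z}}{(1-\epsilon e^{-2z})^2},\qquad 1-s=\frac{(1-e^{-2z})(1-\epsilon^2e^{-2z})}{(1-\epsilon e^{-2z})^2},\qquad \frac1b=\frac{4\epsilon}{(1-\epsilon)^2}.$$
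The only zero of $1-s$ in $\overline\Omega$ is a simple zero at $0$.

The expressions (2) do not change when $u,b,\kappa,1/\zeta$ are multiplied by a common constant. After dividing by $b$, they make sense for complex $\epsilon$ near $[0,e^{-2m_0}]$. The value $\epsilon=0$ corresponds to $\kappa=0$ and $s=e^{-2z}$.

**Lemma 2.** *In both cases, $K_1+1$ and $K_2+1$ are holomorphic $\mathcal Y$-valued functions of the parameter and of small $(q,j,\omega)\in\mathcal X^3$. For small $\psi=(q,j)$ and small $\ell\in\mathcal Y$, equation (6) has a unique small solution*
$$\omega=Z(\text{parameter},\psi,\ell).$$
*The map $Z$ is holomorphic and $Z(\,\cdot\,,0,0)=0$. In case (II), the neighbourhoods and bounds are uniform for $\epsilon\in[0,e^{-2m_0}]$.*

*Proof.* Write $u=U\sinh^2r$. Both $U$ and $\chi$ are close to $1$ in $\mathcal X$.

Outside a small fixed disc about $0$, the function $U-s$ is bounded away from zero. There we use
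$$X^2\phi_i/\phi_i=A(l_i'+l_i^2)+\tfrac12A'l_i,\qquad A=(1-s/U)/J,$$
$$l_1=\coth r+\frac{(U-s)'}{2(U-s)}+\frac{\chi'}\chi,\qquad l_2=\coth r+\frac{U'}{2U}.$$
The functions $A-1$, $A'$, $l_i'$, $l_i^2-1$ and $b/u^2$ all have the decay required in $\mathcal Y$, with uniform bounds.

On a slightly larger disc, (4) shows that the $K_i$ are holomorphic:

- In case (II), neither $u$ nor $u_r$ vanishes there.
- In case (I), $u$ is a holomorphic function of $r^2$ with nonvanishing derivative, so $\partial$ preserves even holomorphic functions. Moreover $u=J(0)r^2+O(r^4)$, so $\Gamma(0)=1=\kappa$.

The maximum principle now bounds $K_i+1$ in $\mathcal Y$. These maps are locally bounded and their point values are holomorphic, so they are holomorphic.

We apply the implicit function theorem at $q=j=\omega=0$, with $b=0$ in case (I). By (4), the $\omega$-derivative of the left side of (6) is $\omega\mapsto\frac12\mathcal M(\varrho\omega)$. Here $\mathcal M$ is given by (5), and $\varrho=\tanh^2r$ in case (I), $\varrho=1-s$ in case (II). Multiplication by $\varrho$ is an isomorphism of $\mathcal X$ onto $\mathcal X_0=\{f\in\mathcal X:f(0)=0\}$.

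It remains to invert $\mathcal M:\mathcal X_0\to\mathcal Y$. The equation $\mathcal Mf=g$ is equivalent to $(\nu f')'=\nu g/(1-s)$, where $\nu=\sinh^2r$ in case (I) and $\nu=(1-s)^{3/2}/s$ in case (II). The factor $\nu$ vanishes only at $0$, to order $2$ or $3/2$. So the unique holomorphic solution has
$$f'(z)=\frac1{\nu(z)}\int_0^z\frac{\nu g}{1-s},$$
with integration along the segment; the fractional powers cancel. At infinity $|\nu|\asymp e^{2|\operatorname{Re}z|}$, and both domains satisfy $|\operatorname{Im}z|\le1+|\operatorname{Re}z|$. Hence $f'$ has the required decay and bound. The equation gives the same for $f''$.

Uniformity in $\epsilon$ follows from compactness. Finally, $Z(\,\cdot\,,0,0)=0$ because hyperbolic space solves (6) with $\ell=0$. ∎

In case (II), the same proof allows one more small complex parameter $h$, with $r=m+h+z$. We use this once, to prove analyticity in $m$.

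By uniqueness, real data give real solutions in all the constructions below.

## 4. Small angular momentum and Theorem B

In parametrization (I), equations (1) and (6) become
$$2b\,q_b=2j_b=J\,Z(b,q,j,\ell). \tag{7}$$
We impose $j|_{b=0}=0$, that is, $P(r,0)=1$.

**Proposition 3.** *There is $\rho>0$ such that, for all small $\ell$, this problem has a holomorphic solution $(q,j):\{|b|<\rho\}\to\mathcal X^2$ of size $O(\|\ell\|)$.*

*Proof.* At $b=0$ and $j=0$ we have $X=\partial_r$, $\phi_2=(1+\varrho q)^{-1/2}\sinh r$ and $\phi_1=\chi\phi_2$. The linearization of the left side of (6) in $(q,\omega)$ is therefore
$$\tfrac12\mathcal M\big(\varrho\,(\omega+(n-1)q)\big).$$
Hence $D_qZ(0)=-(n-1)\,\mathrm{Id}$.

Put $b=\rho t$, and work with bounded holomorphic $\mathcal X$-valued functions on $|t|<1$. The bounded operator
$$\mathcal Ef(t)=\tfrac12\int_0^1\tau^{(n-3)/2}f(\tau t)\,d\tau$$
inverts $2t\partial_t+n-1$. With $q=\mathcal Ef$, the problem becomes
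$$f=JZ(\rho t,\mathcal Ef,j,\ell)+(n-1)\mathcal Ef,\qquad j=\frac\rho2\int_0^tJZ\,dt .$$
At $\rho=0$ and $\ell=0$ it has the solution $f=j=0$. There, the first right-hand side has zero $f$-derivative and the second vanishes identically. The linearized system is thus triangular, with identity operators on the diagonal.

The implicit function theorem gives a solution that depends holomorphically on small $(\rho,\ell)$ and vanishes when $\ell=0$. Now fix a small $\rho>0$. ∎

**Regularity at the centre.** Take $V=S^{n-1}$ and Cartesian coordinates $(x,p)$ on $T^*\mathbb R^n$. Then $r^2=|x|^2$, $b=|x|^2|p|^2-\langle x,p\rangle^2$ and $\xi^2=|p|^2-b/r^2$. Therefore
$$\xi^2-P=|p|^2-J+b\,(B-r^{-2}). \tag{8}$$
Both $J$ and $B-r^{-2}$ are analytic in $(r^2,b)$ near $(0,0)$. So (8) is analytic for small $|x|$ and *all* $|p|\le2$, and it equals $|p|^2-1$ at $x=0$.

For small $|x|$, its zero set is therefore a strongly convex analytic hypersurface around $0$. Legendre duality gives a reversible analytic Finsler metric near the origin. By Lemma 1, reversibility and continuity, this metric has the prescribed Ricci scalar in every direction.

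**Proof of Theorem B.** In case (I), replace $\Sigma$ by the unit disc, $\sinh r$ by $r$, $\cosh r$ by $1$, and the background curvature $-1$ by $0$. Lemma 2 and Proposition 3 hold with the same proofs, now with $\varrho=\nu=r^2$ and no conditions at infinity. Together with (8), they realize $\ell(r)=\varepsilon^2\lambda(\varepsilon r)$ as an Einstein factor for small $\varepsilon$. Rescaling the metric and the coordinates by $\varepsilon$ realizes $\lambda$. ∎

## 5. All angular momenta and Theorem A

Choose $d$ so that $\sinh^2m_0<\rho$. For $m\ge m_0$ we have $m+\overline\Omega\subset\Sigma$, and $\ell_m=\ell(m+\cdot)$ has norm $O(e^{-m}\|\ell\|)$ on $\Omega$.

At fixed $r$ we have $2b\,\partial_b=\tanh m\,\partial_m$. So in parametrization (II), with $(m,z)$ as variables, equations (1) and (6) become
$$\partial_m\psi=\partial_z\psi+\coth m\,\big(JZ,\ JZ-2j\big),\qquad Z=Z(e^{-2m},\psi,\ell_m). \tag{9}$$
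Proposition 3 supplies initial data $\psi(m_0)=O(\|\ell\|)$.

The translations $e^{t\partial_z}f=f(\cdot+t)$, $t\geq0$, form a bounded strongly continuous semigroup on $\mathcal X$. Thus (9) is a semilinear evolution equation, and it has unique local mild solutions.

Its limit as $m\to\infty$ has the line of equilibria $c\psi_0$, where $\psi_0=(1,0)$ and $c$ is a small constant. Indeed, $\kappa=0$, $J=1$, $u/b=e^{2z}/(1+c)$ and $\zeta=0$ give $K_1=K_2=-1$. The linearization of the limit equation at $0$ has generator
$$\mathbf A\psi=\psi'+(\omega,\ \omega-2j),\qquad \omega=D_\psi Z(0,0,0)\psi .$$

### 5.1 Linear stability

**Proposition 4.** *There are a bounded projection $\Pi$ onto $\mathbb C\psi_0$ and constants $C,\alpha>0$ such that $\|e^{t\mathbf A}-\Pi\|\le Ce^{-\alpha t}$ for $t\ge0$.*

We use two standard facts.

- The integral of a strongly continuous family of compact operators is compact [EN, Theorem C.7].
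- Suppose the distance from a strongly continuous semigroup to the compact operators tends to $0$ as $t\to\infty$. Then the spectrum of its generator in $\operatorname{Re}\sigma\ge0$ consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace [EN, Theorem V.3.7].

*Proof.* **Step 1: reduction to eigenvalues.** Now $s=e^{-2z}$, and the variation of $\Gamma/u$ is $k=(sj-q)'-sj$. By (4), the linearization of (6) is
$$\mathcal M\big((1-s)\omega\big)=\big(n-1-(n-2)s\big)k'+2(n-1)k,\qquad \mathcal M=(1-s)\partial_z^2+(2+s)\partial_z .$$
Put $\mathcal K\psi=\omega+(n-1)q$. The terms without a factor $s$ cancel, leaving
$$\mathcal M\big((1-s)\mathcal K\psi\big)=s\,\mathcal D\psi,$$
where $\mathcal D$ is a differential operator of order two with coefficients polynomial in $s$.

For $t>0$ we have $\overline\Omega+t\subset\Omega$. Also $e^{\operatorname{Re}z}|s|\to0$ at infinity. By Montel's theorem, $s\,\mathcal De^{t\partial_z}:\mathcal X^2\to\mathcal Y$ is compact. Hence $\mathcal Ke^{t\partial_z}$ is compact.

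Write $\mathbf A=\mathbf A_0+(\mathcal K,\mathcal K)$, where
$$\mathbf A_0=\partial_z-\begin{pmatrix}n-1&0\\ n-1&2\end{pmatrix}.$$
Then $\|e^{t\mathbf A_0}\|\to0$. By Duhamel's formula and the first fact, $e^{t\mathbf A}-e^{t\mathbf A_0}$ is compact. By the second fact, it suffices to show that $0$ is the only eigenvalue with $\operatorname{Re}\sigma\ge0$, and that it is algebraically simple.

So let $\psi(m)$, $m\in\mathbb R$, be a solution of $\partial_m\psi=\mathbf A\psi$ of one of the following forms:

- (a) $\psi=e^{\sigma m}\psi_1$, with $\operatorname{Re}\sigma\ge0$;
- (b) $\psi=\psi_1+m\psi_0$, in which case we put $\sigma=0$.

We must exclude (b), and show in case (a) that $\psi$ is a constant multiple of $\psi_0$.

**Step 2: factorization of the linearized equation.** Put $\mu=e^m$ and $r=m+z$. Then $\delta P=s(j-q)$ is an infinitesimal deformation of the metric $P=1-s$, $\kappa=0$, and it preserves $K_1+(n-2)K_2$. It determines $\psi$.

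For real $z>0$, write $v=\sqrt{1-s}=\tanh t$. Here $t$ is arclength from the turning point, and $z=\log\cosh t$. Define, at fixed $m$,
$$w=\int_m^r\frac{\delta P}{2v}\,dr=\frac12\int_0^t\delta P\,dt .$$
Then $\delta\Xi=\partial_rw$, and $w$ extends to an odd analytic function of $v\in(-1,1)$.

Let $D=\mu\partial_\mu$ at fixed $r$, and put $D_0=1-D$, $D_1=D^2-D$ and $D_2=D$. For any metric as in §2 with $\kappa=0$, set $S_i=\int D_i\Xi\,dr$. By (3), $S_0=t$ and $dS_i/dt=-\mu^2\phi_i^{-2}$ for $i=1,2$. So $2K_i$ is the Schwarzian derivative $\{S_i;t\}$.

At fixed $r$ we have $\delta S_i=D_iw$. At fixed $t$, therefore,
$$\delta S_i=-f_i\,\frac{dS_i}{dt},\qquad f_i=D_0w-\frac{D_0\Xi}{D_i\Xi}\,D_iw .$$
In the coordinates $(r,v)$ we have $\Xi=v$ and $D=-(s/v)\partial_v$. This gives
$$f_2=w-vw_v,\qquad f_1=f_2+sw_{vv}.$$
The background has $\{S_i;t\}=-2$, so the chain rule for the Schwarzian gives $\delta K_i=-\frac12(X^3-4X)f_i$, where $X=\partial_t$ at fixed $m$. Hence
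$$(X^3-4X)\mathcal Pw=0,\qquad \mathcal Pw:=sw_{vv}+(n-1)(w-vw_v).$$
The function $\mathcal Pw$ is odd in $t$, and the odd solutions of $(X^3-4X)f=0$ are the multiples of $\sinh2t=2v/s$. Thus
$$\mathcal Pw=c_1(m)\,v/s \tag{10}$$
for some function $c_1$.

**Step 3: a nonvanishing Beta integral.** Write $w=a(m)+\tilde w$, where $\tilde w=-\int_z^\infty\delta P/(2v)\,dz$. For $z\ge1$ and $0\le i\le2$,
$$D^i\tilde w=O\big(s\,(1+|m|)\,|e^{\sigma m}|\big).$$
In both cases $a'(m)=c\,e^{\sigma m}$ for a constant $c$. In case (a), $c=\sigma a(0)$. In case (b), $c=-\int_0^\infty s/(2v)\,dz=-\frac12$.

We have $s\mathcal P=v^2D^2+((n-2)v^2-1)D+(n-1)s$. Letting $z\to\infty$ in (10) at fixed $m$ gives $c_1=a''+(n-3)a'$. At fixed $r$ we have $\partial_vm=-v/s$, so (10) can be rewritten as
$$\partial_v\Big[s^{\frac{n-1}2}(vw_v-w)+v\,s^{\frac{n-3}2}a'(m)\Big]=s^{\frac{n-3}2}a'(m). \tag{11}$$

Take $r=0$, so that $m=-z$ and $e^{\sigma m}=s^{\sigma/2}$. The bracket in (11) vanishes at $v=0$. It equals
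$$s^{\frac{n-3}2}\big[(v-v^2)a'-v^2D\tilde w-sw\big],$$
which is $O(s(1+z))$ and so tends to $0$ as $v\to1$. Integrating (11) gives
$$0=c\int_0^1(1-v^2)^{\frac{\sigma+n-3}2}\,dv=\frac c2\,\mathrm{Beta}\Big(\frac12,\frac{\sigma+n-1}2\Big).$$
This Beta value is a quotient of Gamma values in the right half-plane, so it is nonzero. Hence $c=0$, which excludes (b).

In case (a), equation (11) now gives $vw_v=w$, so $w=c_2e^{\sigma r}v$ for a constant $c_2$. If $\sigma\ne0$, then $a=0$, so $w\to0$ as $r\to\infty$ at fixed $m$. This forces $c_2=0$ and $\psi=0$. If $\sigma=0$, then $\delta P=2c_2s$ and $\psi=-2c_2\psi_0$. ∎

### 5.2 Global existence

**Proposition 5.** *For small $\ell$, the solution of (9) exists for all $m\ge m_0$ and satisfies $\|\psi(m)\|\le C\|\ell\|$. The corresponding functions $B,J,\zeta$ are analytic in $(r,b)$ and continue those of Proposition 3.*

*Proof.* Write (9) as $\partial_m\psi=\mathbf A\psi+\mathcal N$, and put $\psi^\perp=\psi-\Pi\psi$. For small $\psi$,
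$$\|\mathcal N\|\le C\big(\|\psi\|\,\|\psi^\perp\|+e^{-2m}\|\psi\|+e^{-m}\|\ell\|\big).$$
The first term bounds the quadratic remainder of the limit equation, which vanishes on the line of equilibria. The second accounts for $\epsilon\neq0$ and uses $Z(\epsilon,0,0)=0$. The third accounts for $\ell_m$.

Let $\mathcal I(m)=\|\psi(m_0)\|+\int_{m_0}^m\|\mathcal N\|$. Proposition 4 and Duhamel's formula give
$$\|\psi(m)\|+\int_{m_0}^m\|\psi^\perp\|\le C\,\mathcal I(m).$$
As long as $\|\psi\|\le\delta$, it follows that
$$\mathcal I(m)\le C\|\ell\|+C\delta\,\mathcal I(m)+C\int_{m_0}^me^{-2\tau}\mathcal I(\tau)\,d\tau .$$
Fix a small $\delta$ with $C\delta\le\frac12$. Gronwall's inequality gives $\|\psi(m)\|\le C'\|\ell\|$, with $C'$ independent of $m$. If $C'\|\ell\|<\delta/2$, the solution never leaves the ball of radius $\delta/2$, so it is global. By uniqueness it agrees with the solution of Proposition 3 where both are defined.

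For analyticity, fix $m_1>m_0$. For $m$ slightly below $m_1$, restrict the solution to the fixed domain $r\in m_1+\Omega$. That is, consider $e^{h\partial_z}\psi(m)$ with $h=m_1-m$. This removes the transport term from (9).

By uniqueness in Lemma 2, the restricted $\omega$ is given by the map $Z$ with the extra parameter $h$, applied to the restricted $\psi$ and to the fixed function $\ell_{m_1}$. The restricted solution therefore solves an ordinary differential equation in $\mathcal X^2$ with holomorphic right-hand side, and so it is analytic in $m$. The allowed range of $h$ does not depend on $m_1$, so these intervals cover $(m_0,\infty)$. ∎

### 5.3 Proof of Theorem A

For each real $r>0$ we now have analytic functions $B,J,\zeta$ solving (1) and (6) on
$$0\le b\le\bar b(r):=\sinh^2\big(\max(m_0,\,r+d/2)\big).$$
The quantities $B\sinh^2r-1$, $J-1$ and $\zeta\sinh^2r$ are uniformly $O(\|\ell\|)$.

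Put $P=J-bB$. Then $P(r,0)=1$. Since $\bar b\ge e^d\sinh^2r$, we also have $P(r,\bar b)<0$ for small $\ell$. On the convex set $|\theta|^2\le\bar b$, the Hessian of $\xi^2-P(r,|\theta|^2)$ in $(\xi,\theta)$ has eigenvalues
$$2,\qquad 2B,\qquad 2(B+J\zeta),$$
which are all positive. Its zero set is thus a compact, strongly convex, analytic hypersurface, symmetric about $0$.

These hypersurfaces define a reversible, analytic, $O(n)$-invariant Finsler metric on $\mathbb R^n\setminus\{0\}$. By (8), it extends analytically over the origin.

By Lemma 1, reversibility and continuity, $\mathrm{Ric}=(-(n-1)+\ell)F^2$ everywhere. The flag curvatures lie between $K_1$ and $K_2$, which equal $-1+O(\|\ell\|)$ by Lemma 2. Finally, $\pm dr$ are unit covectors, so $|dr(y)|\le F(y)$. Closed bounded sets are therefore compact, and the metric is complete. ∎

## 6. Lorentzian signature: proof of Theorem C

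The letters $u,z,w,p,q$ take new meanings in this section.

### 6.1 The equation

On $I\times\mathbb R^{n-1}$, write covectors as $(\xi,\theta)$. Let $\Phi(r,u)$ be analytic for $u$ near the closed unit ball of $\mathbb R^{n-1}$, with $\Phi(0,u)=1$. Define a dual Lagrangian $L^*=E^2$ implicitly by
$$\xi=\Xi(r,\theta,E):=R\,\Phi(r,u),\qquad R=\sqrt{E^2+|\theta|^2},\quad u=\theta/R .$$

For small $|r|$, the equation $\xi=R\,\Phi(r,\theta/R)$ determines $R$ analytically on a conic neighbourhood of $\{\xi\ge|\theta|\}\setminus\{0\}$. There $L^*=R^2-|\theta|^2$ is analytic, and it tends smoothly to $\xi^2-|\theta|^2$ as $r\to0$. Its Legendre transform $L$ is therefore a proper analytic Lorentz–Finsler metric for small $|r|$.

Consider a unit timelike geodesic, and put $T=\Xi_E=dt/dr$. The spatial translations give Jacobi fields. As in Lemma 1, their components $Y_a$ orthogonal to the geodesic have Gram matrix $G=-T\,\Xi_{\theta\theta}^{-1}$. Their Wronskians are the Poisson brackets $\{\theta_a,\theta_b\}=0$, so $g(\nabla Y_a,Y_b)$ is symmetric. Hence $\nabla Y=YW$ with $W=\frac12G^{-1}\dot G$, and $\mathrm{Ric}=-\operatorname{tr}(\dot W+W^2)$.

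With primes denoting $\partial_r$, this reads
$$2T^2\,\mathrm{Ric}=\operatorname{tr}\mathcal S[\Xi_{\theta\theta}]-(n-1)\mathcal S[T],\qquad \mathcal S[Q]:=Q''Q^{-1}-\tfrac32(Q'Q^{-1})^2 .$$

For a function $f(u)$, put
$$\tau_f=f-u\cdot\nabla f,\qquad N_f=(\mathrm{Id}-uu^{\mathsf T})\nabla^2f .$$
Then $T=\sqrt{1-|u|^2}\,\tau_\Phi$ and $\Xi_{\theta\theta}=(\tau_\Phi\mathrm{Id}+N_\Phi)(\mathrm{Id}-uu^{\mathsf T})/R$. Right factors independent of $r$ do not affect $\mathcal S$. So $\mathrm{Ric}=\lambda(r)L$ is equivalent to
$$\operatorname{tr}\mathcal S[\tau_\Phi\mathrm{Id}+N_\Phi]-(n-1)\mathcal S[\tau_\Phi]=2\lambda\,(1-|u|^2)\,\tau_\Phi^2. \tag{12}$$

### 6.2 Existence

Consider even power series $f=\sum_{k\text{ even}}f_k$, with $f_k$ homogeneous of degree $k$. Let $|f_k|$ be the sum of the absolute values of the coefficients of $f_k$. Let $\mathcal W_i$ be the Banach space with norm $\sum(1+k)^i2^k|f_k|$. Then $\mathcal W_0$ is a Banach algebra, and $f\mapsto\tau_f$ and the entries of $f\mapsto N_f$ are bounded maps $\mathcal W_2\to\mathcal W_0$.

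The operator $\mathcal Qf=\operatorname{tr}N_f$ satisfies
$$\mathcal Qf_k=\Delta f_k-k(k-1)f_k,\qquad |\Delta f_k|\le k(k-1)|f_k| .$$
By a Neumann series, $\mathcal Q$ is an isomorphism from $\mathcal W_2^0=\{f\in\mathcal W_2:f(0)=0\}$ onto $\mathcal W_0$ modulo constants. Its range is annihilated by the bounded functional
$$\langle f\rangle=\sum_k\frac{\Delta^{k/2}f_k}{k!},$$
so the range equals the kernel of this functional. Since $\langle1-|u|^2\rangle=2-n\ne0$, the map
$$(f,\lambda)\longmapsto\mathcal Qf-2\lambda(1-|u|^2)$$
is an isomorphism $\mathcal W_2^0\times\mathbb R\to\mathcal W_0$.

Equation (12) is affine in $(\Phi'',\lambda)$, and this isomorphism is its linear part at $\Phi=1$. It therefore determines $\Phi''$ and $\lambda$ as analytic functions of $(\Phi,\Phi')$, for $\Phi$ near $1$. Solving the resulting ODE gives, for every $\Psi_1\in\mathcal W_2^0$, an analytic Einstein metric with
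$$\Phi=1+r\Psi_1+\tfrac12r^2\Psi_2+\cdots .$$

### 6.3 The Einstein factor need not be constant

Put
$$[f,g]=\operatorname{tr}(N_fN_g+\tau_fN_g+\tau_gN_f),\qquad \mathcal C(f)=\operatorname{tr}(N_f^3+3\tau_fN_f^2+3\tau_f^2N_f).$$
For $Q=\mathrm{Id}+ra+\frac12r^2b+\frac16r^3c+\cdots$ we have
$$\operatorname{tr}\mathcal S[Q]=\operatorname{tr}(b-\tfrac32a^2)+r\operatorname{tr}(c-4ab+3a^3)+O(r^2).$$
Suppose $\langle[\Psi_1,\Psi_1]\rangle=0$. Then the first two orders of (12) give $\lambda(0)=0$ and
$$\mathcal Q\Psi_2=\tfrac32[\Psi_1,\Psi_1],\qquad 2(2-n)\lambda'(0)=\big\langle3\,\mathcal C(\Psi_1)-4[\Psi_1,\Psi_2]\big\rangle. \tag{13}$$

In general, the Taylor recursion makes $\lambda'(0)$ a polynomial function of $\Psi_1$. It is therefore enough to show that this polynomial is nonzero at one complex $\Psi_1$.

Let $z=(u_1+iu_2)/\sqrt2$, $w=\bar z$ and $e=zw$, and take
$$\Psi_1=p+q,\qquad p=w^2,\quad q=z^4 .$$
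Give $z^aw^b$ the weight $a-b$. The functional $\langle\cdot\rangle$ vanishes on monomials of nonzero weight, and
$$\langle e^j\rangle=1,\ 1,\ \tfrac23,\ \tfrac25,\ \tfrac8{35}\qquad(j=0,\dots,4).$$
The terms of $[\Psi_1,\Psi_1]$ have weights $-4$, $2$ and $8$, so (13) applies.

For functions of $z$ and $w$, only a $2\times2$ block of $N_f$ contributes to the traces. If $f$ has degree $k$, then $\tau_f=(1-k)f$, and in the coordinates $(z,w)$ that block is
$$N_f=\begin{pmatrix}f_{zw}&f_{ww}\\ f_{zz}&f_{zw}\end{pmatrix}-(k-1)\begin{pmatrix}zf_z&zf_w\\ wf_z&wf_w\end{pmatrix}.$$
In particular,
$$N_p=\begin{pmatrix}0&2(1-e)\\0&-2w^2\end{pmatrix},\qquad N_q=\begin{pmatrix}-12z^4&0\\12z^2(1-e)&0\end{pmatrix}.$$
Hence $[p,p]=8w^4$ and $[p,q]=z^2(24-48e+42e^2)$. Using
$$\mathcal Q(z^2e^j)=z^2\big(2j(j+2)e^{j-1}-(2j+2)(2j+1)e^j\big),$$
the first equation in (13) gives
$$\Psi_2=-w^4+\tfrac15z^2(-84+32e-21e^2)+\text{const}\cdot z^8 .$$

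The terms of weight zero in the second equation are as follows.

| Term | Value | $\langle\cdot\rangle$ |
|---|---|---|
| $[q,w^4]$ | $144e^2(1-e)^2+72e^4$ | $1056/35$ |
| $[p,z^2]$ | $4-8e+8e^2$ | $4/3$ |
| $[p,z^2e]$ | $12e-42e^2+42e^3$ | $4/5$ |
| $[p,z^2e^2]$ | $24e^2-96e^3+100e^4$ | $16/35$ |
| weight-zero part of $\mathcal C(\Psi_1)$ | $-288e^2(1-e)^2-108e^4$ | $-1824/35$ |

Thus $\langle[\Psi_1,\Psi_2]\rangle=-\frac{1056}{35}-\frac{96}5=-\frac{1728}{35}$, and
$$2(2-n)\lambda'(0)=\frac{-3\cdot1824+4\cdot1728}{35}=\frac{288}7\ne0 .$$
So $\lambda'(0)\ne0$ for some real even polynomial $\Psi_1$ of degree at most four. The corresponding metric proves Theorem C. ∎
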